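# Stable solutions in ℝ³ and De Giorgi's conjecture in ℝ⁴ for general nonlinearities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded stable solutions of $-\Delta u=f(u)$ in $\mathbb R^3$, and bounded monotone solutions in $\mathbb R^4$, are one-dimensional for a large class of $f$. The class contains an open dense subset of $C^1$, every real-analytic $f$ without a certain triple resonance, and double-well potentials with arbitrarily degenerate wells. We also answer a question of Nordmann on stable patterns in strictly convex domains.

## 1. Introduction

Let $f\in C^1(\mathbb R)$ and $W'=-f$. A solution of
$$-\Delta u=f(u)\tag{1}$$
is *stable* if $\int|\nabla\varphi|^2-f'(u)\varphi^2\ge0$ for all compactly supported $\varphi$. It is *one-dimensional* (1D) if it is a function, possibly constant, of one linear coordinate.

The Casten–Holland–Matano theorem says that, for every $f$, stable Neumann solutions in bounded convex domains are constant. Nordmann [N] studies unbounded domains. Without a nondegeneracy assumption his classification requires $|\Omega\cap B_R|=O(R^2)$. The basic case beyond this growth is $\mathbb R^3$, the first open case of Dancer's conjecture [D2] that bounded stable solutions of (1) are 1D in low dimensions.

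**Known results.**

- For arbitrary $f$, bounded stable solutions in $\mathbb R^2$ and bounded monotone solutions in $\mathbb R^3$ are 1D [BCN, GG, AC, AAC].
- There are Liouville theorems for classes of $f$ without transition layers: in $\mathbb R^3$ [D1], and for $f\ge0$ up to dimension 10 [DF].
- For $f=u-u^3$, stable solutions in $\mathbb R^3$ were classified in 2026, independently in [C+] and [L+]. With Savin's theorem [S], this gives De Giorgi's conjecture in $\mathbb R^4$. The preprint [O] announces the stable classification for this $f$ up to $\mathbb R^7$, which is optimal [PW].

The proofs in [C+, L+] rest on the Wang–Wei theory [WW] of exponentially interacting layers, which needs nondegenerate wells. Savin's theorem is also proved for nondegenerate wells. For degenerate wells there are density estimates [SaZ], but to my knowledge neither classification was known.

**New results.** Say that $f$ *changes sign finitely often* on $[a,b]$ if $[a,b]$ is a finite union of intervals on each of which $f\ge0$ or $f\le0$. Say that $f$ is *admissible* on $[a,b]$ if:

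- **(A1)** $f$ has finitely many zeros in $[a,b]$.
- **(A2)** If $f$ changes from negative to positive at $c$ and $f'(c)=0$, then $\liminf_{t\to c}(t-c)f'(t)/f(t)>1$.
- **(A3)** If $W$ takes the same value at three zeros of $f$ where $f'\le0$, then that value is $\min_{[a,b]}W$.

Every real-analytic $f\not\equiv0$ satisfies (A1) and (A2). The following are admissible on every compact interval:

- all nonzero polynomials of degree at most 5, and $\sin u$;
- every $f$ with simple zeros at which $W$ takes distinct values (an open dense condition in $C^1[a,b]$);
- every bistable $f$ with $f'>0$ at its middle zero, however flat the two wells are.

Below, $a=\inf u$ and $b=\sup u$.

**Theorem A.** *A bounded stable solution of (1) in $\mathbb R^3$ is 1D in each of these cases:*

- *(I) $f$ is admissible on $[a,b]$;*
- *(II) $f$ changes sign finitely often on $[a,b]$, and $f(a)=f(b)=0$.*

**Theorem B.** *Let $u$ be a bounded solution of (1) in $\mathbb R^4$ with $\partial_4u>0$. If $f$ is admissible on $[a,b]$, then $u$ is 1D. The same holds if $f$ merely changes sign finitely often and the limits of $u$ as $x_4\to\pm\infty$ are 1D, for instance constant.*

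**Theorem C.** *Consider bounded stable solutions of (1) with Neumann boundary conditions.*

- *(i) In $\mathbb R^3\times\omega$, with $\omega$ smooth, bounded and convex, they are 1D under (I) or (II).*
- *(ii) For $n\ge11$ there are a polynomial $f$ and a uniformly smooth unbounded convex domain in $\mathbb R^n$, with all principal curvatures positive, that admit a nonconstant one.*

Part (ii) answers negatively the question in [N] of whether strict convexity can replace the growth condition. I do not settle Dancer's conjecture in $\mathbb R^3$ for completely arbitrary $f$.

**Method.** The global strategy is that of Chan, Fernández-Real, Figalli and Serra [CFFS], also followed in [C+, L+]. One isolates a cluster of bad points, runs Pogorelov's argument [P] on a level set, and ends with a logarithmic cutoff.

In our generality there are no decay, separation or curvature estimates for the layers, and two new ingredients replace them. First, we separate adjacent layers using convex functions of $\nabla u$, which are exact subsolutions of the linearized equation (Section 5). The resulting error is a small multiple of the curvature of the neighbouring layers. Second, we absorb this error by summing over all generations of neighbours (Lemma 7 and Section 6).

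## 2. One-dimensional limits

Let $u$ be a nonconstant bounded stable solution in $\mathbb R^n$. It is bounded in $W^{3,q}$ on unit balls, uniformly, for all $q<\infty$. Put
$$w=|\nabla u|,\qquad \nu=\nabla u/w,\qquad d\gamma=w^2|\nabla\nu|^2dx,$$
with density $0$ where $w=0$. Stability gives a function $h>0$ with $\Delta h+f'(u)h=0$, and the Sternberg–Zumbrun inequality [StZ]
$$\int\varphi^2d\gamma\le\int w^2|\nabla\varphi|^2.\tag{2}$$

Let $\mathcal L$ be the set of 1D functions that are $C^2_{\rm loc}$ limits of translates of $u$. These are stable. So each is either a constant $c$ with $f(c)=0$ and $f'(c)\le0$, or a strictly monotone profile joining two constants of $\mathcal L$.

Given $\kappa\in(0,1)$, call $x$ *good* if $\|u(x+\cdot)-v\|_{C^2(\overline B_{1/\kappa})}<\kappa$ for some $v\in\mathcal L$. Let $\mathcal B$ be the closed set of the remaining, *bad*, points.

**Lemma 1.** *There is $L=L(\kappa)\ge1/\kappa$ with $\gamma(B_L(x))\ge1/L$ for all $x\in\mathcal B$. Moreover $\int_{B_R(x)}w^2=o(R^n)$ and $\gamma(B_R(x))=o(R^{n-2})$, uniformly in $x$.*

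*Proof.* If the first claim fails, translates centred at bad points converge to a solution $v$ whose gradient has locally constant direction on $\{\nabla v\ne0\}$. Unique continuation for the linearized equation shows that $v$ is 1D, a contradiction.

By (2), $\gamma(B_R(x))\le CR^{n-2}$. So bad points fill a fraction $O_\kappa(R^{-2})$ of $B_R(x)$. At a good point $y$, the mean of $w^2$ over $B_{1/\kappa}(y)$ is at most $C\kappa$, because monotone profiles satisfy $\int v'^2\le C$. Averaging over $y$ and letting $\kappa\to0$ gives the bound on $\int w^2$. Then (2) gives the bound on $\gamma$. ∎

**Lemma 2.** *(i) $W$ takes the same value at all constants of $\mathcal L$. (ii) If $W_*=\min_{[a,b]}W$, then $w^2/2\le W(u)-W_*$, and $W>W_*$ on $(a,b)$.*

*Proof.* Let $P=W(u)-w^2/2$. Then $\nabla P=w^2\big((\operatorname{div}\nu)\nu-\nabla_\nu\nu\big)$.

(i) By Cauchy–Schwarz and Lemma 1, $\int_{B_R(x)}|\nabla P|=o(R^{n-1})$. Let $\bar P(x,R)$ be the mean of $P$ on $B_R(x)$. The means of $|P-\bar P|$ and of $w^2$ then tend to $0$ uniformly in $x$. So does the mean of $f(u)^2=-f(u)\Delta u$, by integration by parts. Hence every point of
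$$\bigcap_{R_0}\overline{\{\bar P(x,R):x\in\mathbb R^n,\ R\ge R_0\}}$$
is a critical value of $W$. This set is a nested intersection of compact intervals, so by Sard's theorem it is a single point. It contains $W(c)$ for every constant $c\in\mathcal L$.

(ii) This is Modica's argument [M1]. From $\Delta P=(\Delta u)^2-|D^2u|^2$ one gets $w^2\Delta P\le2W'(u)\nabla u\cdot\nabla P$. If $\inf P<W_*$, some limit $v$ of translates attains this infimum, necessarily where $\nabla v\neq0$. By the strong minimum principle its $P$ is constant. Then $|\nabla v|\ge c>0$ everywhere, which is impossible for bounded $v$.

Finally, if $W(t)=W_*$ with $a<t<b$, then $w\le C|u-t|$, so $u\equiv t$. ∎

**Under (I) or (II), $\mathcal L$ contains at most two constants.** In case (I), three constants would all minimize $W$ by (i) and (A3), contradicting (ii). In case (II), the strong maximum principle, applied to limits along extremizing sequences, gives $a,b\in\mathcal L$. Lemma 2 then excludes any other constant.

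For a constant $c\in\mathcal L$ and small $\delta$, let $U_c=\{|u-c|<\delta\}$. Unless $f$ changes from negative to positive at an interior point $c$, there is $c'\in\{c,c\pm\delta\}$ with
$$(c'-u)f(u)\ge0\quad\text{in }U_c.\tag{3}$$
The exception occurs only in case (I). It never occurs at an end of a monotone profile, since $W>W(c)$ on the range of the profile.

**Lemma 3.** *Assume (3). Let $m\ge0$ have compact support and be locally Lipschitz on $\{w>0\}$, with $m\nabla u$ Lipschitz. Suppose $\partial U_c$ is $C^1$ near $\operatorname{supp}m$. Then*
$$\int_{U_c}mw^2\le2\delta\int_{U_c}w|\nabla m|+2\delta\int_{\partial U_c}mw.$$

*Proof.* Integrate $\operatorname{div}\big((c'-u)m\nabla u\big)\le-mw^2+2\delta w|\nabla m|$. ∎

**Proof of Theorem A when $\mathcal L$ contains only constants.** Take $\delta$ so small that the complement $E$ of $\bigcup U_c$ is nonempty, and take $\kappa<\delta$. Then $E\subset\mathcal B$.

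For $\zeta$ compactly supported in $U_c$ we have $\int w^2\zeta^2\le C\int|\nabla\zeta|^2$. Under (3) this follows from Lemma 3. In the exceptional case, stability tested with $(u-c)\zeta$ gives
$$\int\big[(u-c)^2f'(u)-(u-c)f(u)\big]\zeta^2\le\delta^2\int|\nabla\zeta|^2.$$
By (A2) this bounds $\int(u-c)f(u)\zeta^2$, and we conclude by testing (1) with $(u-c)\zeta^2$.

Let $N(R)$ count the points in $B_R$ of a maximal 1-separated subset of $E$. Cutting off near $E$ gives $\int_{B_R}w^2\le C(R+N(3R))$. By Lemma 1 and (2),
$$N(R)\le CR^{-2}\big(R+N(12R)\big)$$
for large $R$. Starting from $N(R)\le CR^3$, two applications give $N(R)\to0$. This contradicts $E\ne\emptyset$. ∎

## 3. Set-up in the presence of layers

In Sections 3–6, $n=3$ and $\mathcal L$ consists of two constants $c_-<c_+$ and rigid motions of the monotone profile joining them. Normalize $W(c_\pm)=0$. Condition (3) holds on both parts of $U=U_{c_-}\cup U_{c_+}$. We suppose that $u$ is not 1D and seek a contradiction.

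**Constants.** Put $\theta=10^{-3}$. We choose, in this order, $\delta$ small, $\varepsilon<10^{-2}$ small, $\kappa$ small, and $r_0\ge10^4L$ large. Constants $c,C$ do not depend on these choices, while $C_1$ may. Since $u$ is not 1D, $\mathcal B\neq\emptyset$ for small $\kappa$.

**The layer.** Let $\Sigma=\{u=(c_-+c_+)/2\}$. Its good points form a $C^2$ surface $\Sigma^g$. "Intrinsic" refers to distance in $\Sigma^g$, and $B^\Sigma$ denotes intrinsic balls.

The gradient line through $y\in\Sigma^g$ crosses the range $c_-+\delta<u<c_+-\delta$ within length $L$. Let $\mathcal S$ be the union of these arcs, and $\pi:\mathcal S\to\Sigma^g$ the projection along them. Points at distance at least $L$ from $\mathcal B$ lie in $\mathcal S\cup\overline U$. For small $\kappa$:

- $\pi$ is locally $(1+\varepsilon)$-bi-Lipschitz on each level set;
- on $\mathcal S$, $|w/\sqrt{2W(u)}-1|\le\varepsilon$ and $|\nabla\nu|\le1$;
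- $\nu$ varies by at most $\theta$ on each arc.

Define
$$\tau=\int_{c_-+\delta}^{c_+-\delta}\sqrt{2W},\qquad \mu=\tau^{-1}\pi_*(\gamma|_{\mathcal S}).$$
Let $\mathrm{II}$ denote the second fundamental form of a level set. For $y\in\Sigma^g$ and $e=\nu(y)$, the functions $\sigma=\partial_iu/\partial_eu$ solve the uniformly elliptic equation $\operatorname{div}((\partial_eu)^2\nabla\sigma)=0$ in $B_1(y)$. Interior estimates give $|\mathrm{II}(y)|^2\le C\gamma(B_1(y))$. So, for $E\subset\Sigma$ at distance at least $L$ from $\mathcal B$,
$$\int_E|\mathrm{II}|^2\le C\mu(\text{intrinsic 2-neighbourhood of }E).\tag{4}$$

**Flat cells.** Let $d_*(x,x')$ be the infimum of the lengths of paths from $x$ to $x'$ whose interior avoids $\Sigma$. For $x\notin\Sigma$ let $D(x,s)=\{d_*(x,\cdot)<s\}$. We often use the fact that a path in $\Sigma^g$ can be pushed slightly to either side.

Call $D(x,s)$ *flat* if it is at distance at least $L$ from $\mathcal B$ and, for some unit vector $e$, we have $\min_\pm|\nu\pm e|\le\theta$ on $\Sigma\cap D(x,s)$. Let $\rho_\infty(x)$ be the supremum of such $s$, or $0$ if there is none. It is 1-Lipschitz for $d_*$.

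Suppose $D(x,s)$ is flat. By continuation, each point of $\Sigma\cap D(x,s/10)$ lies on a graph in $\Sigma\cap D(x,s)$. This graph has slope at most $2\theta$ and lies over the disc of radius $s/2$ in $e^\perp$ centred at the projection of $x$.

Paths from $x$ cannot cross these graphs. So there are at most two of them, one below $x$ and one above. We call them the *sheets*. If there are two, $\nu$ is close to $e$ on one and to $-e$ on the other, because the region between them lies on one side of the level of $\Sigma$. Moving between the sheets shows that $d_*$ is comparable to Euclidean distance on $D(x,s/100)\setminus\Sigma$.

**Lemma 4.** *If $\rho_\infty(x)\le s$ and $s\ge L$, then either $\operatorname{dist}(x,\mathcal B)\le Cs$ or $\mu(\Sigma^g\cap D(x,Cs))\ge c/\log s$.*

*Proof.* Suppose the first alternative fails. Since $D(x,2s)$ is not flat, it contains $y,y'\in\Sigma$ with $\min_\pm|\nu(y)\pm\nu(y')|>\theta$.

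Suppose $\Sigma$ extended from both points as graphs over tangent discs of radius $100s/\theta$, with normal within $\theta/100$ of the central one. The two graphs would then cross transversally, which is impossible. So on one such graph, of radius at most $100s/\theta$, the normal oscillates by $\theta/100$.

A function on a disc of radius at most $Cs$, with bounded Lipschitz constant and oscillation at least $c$, has Dirichlet energy at least $c/\log s$. Now apply (4). ∎

**An isolated cluster.** Let $Z=\mathcal B\cup\{\rho_\infty\le3r_0\}$. By Lemmas 1 and 4, $\gamma(B_{C_1}(z))\ge1/C_1$ for all $z\in Z$. Since $\gamma(B_R)=o(R)$, each component of the $\Lambda$-neighbourhood of $Z$ is bounded, for every $\Lambda$. (This observation is from [L+].) Let $Z_\Lambda$ be the part of $Z$ in one component, and let $N\geq1$ be the size of a maximal 1-separated subset of $Z_\Lambda$.

We take $\Lambda$ much larger than every other parameter and work only within distance $\Lambda$ of $Z_\Lambda$. No other point of $Z$ lies in that region. No constant will depend on $\Lambda$.

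Let $\mathcal N$ be the closed $Cr_0$-neighbourhood of $Z_\Lambda$, with $C\geq100$ large. Let $\mathcal B_L$ be the open $L$-neighbourhood of $\mathcal B\cap Z_\Lambda$, and put $\beta=\gamma(\mathcal B_L)/\tau$. By Lemma 1, a 1-separated subset of $\mathcal B\cap Z_\Lambda$ has at most $C_\kappa\beta$ points, where $C_\kappa$ is independent of $r_0$. By Lemma 4,
$$\beta+\mu(\Sigma^g\cap\mathcal N)\ge N/C_1.\tag{5}$$

Fix an intrinsic 1-net $Y$ of $\Sigma\cap\partial\mathcal N$. Put $N_{-1}=C_1N$, with $C_1$ so large that $N_{-1}$ exceeds $\#Y$ and the area of $\Sigma^g\cap\mathcal N$.

For a finite set $X$ with $Y\subset X\subset\Sigma\setminus\operatorname{int}\mathcal N$, define $r=r_X$ on $\Sigma^g$ by
$$r=1\ \text{ in }\mathcal N,\qquad r=\max\{1,\operatorname{dist}_{\Sigma^g}(\cdot,X)\}\ \text{ outside }\mathcal N.$$
It is intrinsically 1-Lipschitz. Let $V(s)$ be the area of $\{r<s\}$.

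## 4. Three geometric lemmas

In geodesic polar coordinates on a surface in $\mathbb R^3$, the area element satisfies $J''\le\frac12|\mathrm{II}|^2J$, by the Gauss equation. Let $O$ be a region swept by minimizing geodesics of length at most $s$ that issue from $z$ with directions in a set $\Theta$. Integrating the differential inequality three times gives
$$|O|\le\tfrac12|\Theta|s^2+\tfrac14\int_O\big(s-\operatorname{dist}(z,\cdot)\big)^2|\mathrm{II}|^2.\tag{6}$$
In the next two lemmas we argue as if the level sets were smooth. The general case follows by $C^2$ approximation.

**Lemma 5.** *For $s\ge1/\varepsilon$,*
$$V(s)\le C(\#X+N_{-1})s^2+\tfrac14\int(s-r)_+^2d\mu+C\varepsilon s^2\mu\{r<2s\}.$$

*Proof.* Lift $X$ and $\{r<s\}\setminus\mathcal N$ by $\pi$ to a level $\{u=t\}\cap\mathcal S$. Each lifted point is joined to the nearest point of the lifted $X$ by a minimizing geodesic of length less than $(1+\varepsilon)s$. These geodesics exist because $Y\subset X$: almost minimizing paths project to within distance 2 of $\Sigma\setminus\operatorname{int}\mathcal N$, far from the bad set.

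Apply (6) to each Voronoi cell, with radius $(1+\varepsilon)s$. The weight in (6) is at most $(s-r\circ\pi)_+^2+C\varepsilon s^2$, and is supported where $r\circ\pi<2s$. Average in $t$ against $\tau^{-1}\sqrt{2W(t)}\,dt$. The coarea formula $d\gamma\ge|\mathrm{II}|^2w\,dA\,dt$ gives the result. ∎

**Lemma 6.** *There is an absolute $\varepsilon_0>0$ with the following property. Suppose $B^\Sigma(y,100\lambda)$ misses $\mathcal N$ and $\int_{B^\Sigma(y,100\lambda)}|\mathrm{II}|^2\le\varepsilon_0$. Then:*

- *(i) every intrinsic ball of radius $s$ centred in $B^\Sigma(y,50\lambda)$, with $s\le50\lambda$, has area at least $cs^2$;*
- *(ii) if $|p-y|\le3\lambda$, the component $S$ of $\Sigma\cap B_{5\lambda}(p)$ through $y$ lies in $B^\Sigma(y,10\lambda)$ and divides $B_{5\lambda}(p)$ into two parts of volume at least $c\lambda^3$.*

*Proof.* Scale so that $100\lambda=1$. By the Michael–Simon inequality, the area $A(s)$ of an intrinsic ball satisfies $A^{1/2}\le CA'+C\varepsilon_0^{1/2}A^{1/2}$. This gives (i). By (6), $B^\Sigma(y,1)$ has area at most 4.

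Fix a small $\omega>0$. Consider geodesics of length $1/2$ starting in $B^\Sigma(y,\omega)$. By (i) and invariance of the Liouville measure, the mean of $\int|\mathrm{II}|$ along them is at most $C\varepsilon_0^{1/2}\omega^{-2}$. So for some $z_0\in B^\Sigma(y,\omega)$, the directions with $\int|\mathrm{II}|>\omega$ have measure at most $C\varepsilon_0^{1/2}\omega^{-3}$. By (6), the minimizing geodesics in these directions cover an area that tends to $0$ with $\varepsilon_0$.

Along the other geodesics, both the tangent and $\nu$ vary by at most $\omega$. By (i), for small $\varepsilon_0$ every point of $B^\Sigma(y,1/4)$ is within $\omega$ of one of these. Hence
$$\int_{B^\Sigma(y,1/4)}|\nu-\nu(z_0)|\le C\omega,\qquad |z-y|\ge\operatorname{dist}_{\Sigma^g}(z,y)-C\omega\ \text{ on }B^\Sigma(y,1/4).$$

The second inequality gives $S\subset B^\Sigma(y,10\lambda)$. So $S$ is a connected, properly embedded surface in $B_{5\lambda}(p)$, and it separates this ball into two parts. Let $O$ be either part. Let $\zeta\ge0$ be a cutoff in the ball, equal to 1 on $B_\lambda(y)$, and let $e=\nu(z_0)$. Then
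$$\Big|\int_O\partial_e\zeta\Big|=\Big|\int_S\zeta\,\nu\cdot e\Big|\ge c-C\omega.$$
Thus $|O|\ge c$. ∎

We now define the generations of neighbours. For $k\ge0$, let $A_k(\lambda)$ consist of $\Sigma^g\cap\mathcal N$ together with the points of $\Sigma\setminus\mathcal N$ that can be reached from $\mathcal N$ by a path of length less than $\lambda$ with at most $k$ interior points on $\Sigma$. For $y\in A_k(\lambda)$ and $y'\in\Sigma^g$,
$$\operatorname{dist}_{\Sigma^g}(y,y')<s\Rightarrow y'\in A_k(\lambda+s),\qquad d_*(y,y')<s\Rightarrow y'\in A_{k+1}(\lambda+s).\tag{7}$$
Let $X_k$ be the union of $Y$ and a maximal intrinsically $\lambda$-separated subset of $A_k(\lambda)\setminus\mathcal N$. Put
$$N_k=\#X_k+N_{-1},\qquad G_k(\lambda)=\mu(A_k(\lambda)).$$

**Lemma 7.** *For $\lambda\ge1/\varepsilon$ and $k\geq0$, $\;N_k\le C\big(N_{k-1}+G_k(C\lambda)\big)$.*

*Proof.* First, $A_k(\lambda)\setminus\mathcal N$ is covered by $CN_{k-1}$ sets $D(p,3\lambda)$. To see this, start each path at its last point in $\mathcal N$. If it then has an interior point on $\Sigma$, the last such point is within intrinsic distance $\lambda$ of some $x\in X_{k-1}$, and one of $p=x\pm\nu(x)$ serves. For the other paths, $N_{-1}$ points near $\partial\mathcal N$ serve, provided $C_1$ is large. This is because $\Sigma$ is there locally empty or a single nearly flat graph.

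Take a maximal intrinsically $300\lambda$-separated set $X'\subset A_k(\lambda)\setminus\mathcal N$, and consider the disjoint balls $B^\Sigma(y,100\lambda)$, $y\in X'$. At most $\#Y$ of them meet $\mathcal N$. By (4) and (7), at most $CG_k(C\lambda)$ of the others have $\int|\mathrm{II}|^2>\varepsilon_0$.

Consider the remaining centres that lie in one $D(p,3\lambda)$. Lemma 6 gives disjoint surfaces through them, each separating $B_{5\lambda}(p)$. Each is reached from $p$ without crossing the others. Their far sides from $p$ are therefore disjoint, so there are at most $C$ of them. Hence $\#X'\le C(N_{k-1}+G_k(C\lambda))$.

Finally consider the disjoint balls $B^\Sigma(x,\lambda/4)$, $x\in X_k\setminus Y$. All but $\#Y+CG_k(C\lambda)$ of them have area at least $c\lambda^2$, by Lemma 6(i). By Lemma 5 for $X'\cup Y$, their total area is at most $C\lambda^2(\#X'+N_{-1}+G_k(C\lambda))$. ∎

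## 5. Separating the layers

The following stability inequality on $\Sigma$ is the core of the proof. Its test function may take unrelated values on sheets that are close together in space.

**Proposition 8.** *Let $K\geq2$. Let $F_0:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to 1 near 0 and to 0 on $[K,\infty)$. Let $r=r_{X_k}$, $\ell\ge\lambda$ and $F=F_0(\cdot/\ell)$. For large $\ell$,*
$$\frac\beta4+\int F(r)^2d\mu\le2\int F'(r)^2dA+\varepsilon G_{k+1}(6K\ell)+o(1)N_k.$$
*Here $o(1)\to0$ as $\ell\to\infty$. Both this rate and the threshold for $\ell$ are independent of $k$, $\lambda$ and $\Lambda$.*

*Proof.* **Step 1: subsolutions.** For $\vartheta\in[0,\pi]$ let
$$\psi(\vartheta)=\begin{cases}1,&\vartheta\le\pi/8,\\ \cos\frac23(\vartheta-\frac\pi8),&\pi/8\le\vartheta\le7\pi/8,\\0,&\vartheta\ge7\pi/8.\end{cases}$$
For a unit vector $e$ put $v_e=w\,\psi(\angle(\nu,e))$. Thus $v_e=w$ when $\nu$ is near $e$, and $v_e=0$ when $\nu$ is near $-e$.

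The function $p\mapsto|p|\psi(\angle(p,e))$ is 1-homogeneous, and its square is $C^{1,1}$ and piecewise smooth. Where it is positive, its Hessian on the unit sphere has tangential eigenvalues $\psi+\psi''$ and $\psi+\psi'\cot\vartheta$. Both are at least $\psi/3$. Since $\Delta\nabla u=-f'(u)\nabla u$, the function $v=v_e$ satisfies
$$v\big(\Delta v+f'(u)v\big)\ge\tfrac13v^2|\nabla\nu|^2\quad\text{a.e. on }\{v>0\}.$$
Write $\tilde\nabla v=\nabla v-v\nabla\log h$. Then $v\tilde\nabla v\in W^{1,q}_{\rm loc}$ and
$$\operatorname{div}(v\tilde\nabla v)\ge|\tilde\nabla v|^2+\tfrac13v^2|\nabla\nu|^2\quad\text{a.e.}\tag{8}$$
For $v=w$ the same holds with $1$ in place of $\frac13$.

**Step 2: a partition of unity off $\Sigma$.** Let $\rho=\min(\rho_\infty,\ell^{3/4})$. Choose a maximal family of points $x_\alpha\notin\Sigma$, $\alpha\geq1$, such that $\rho_\alpha:=\rho(x_\alpha)\ge r_0$ and the sets $D(x_\alpha,10^{-4}\rho_\alpha)\setminus\Sigma$ are disjoint. Put
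$$\varphi_\alpha=\Big(1-\frac{10^3d_*(x_\alpha,\cdot)}{\rho_\alpha}\Big)_+,\qquad \varphi_0=\Big(3-\frac{2\rho}{r_0}\Big)_+,\qquad \xi_\alpha=\frac{\varphi_\alpha^4}{\sum_{\alpha'\geq0}\varphi_{\alpha'}^4}.$$
By maximality the denominator is bounded below. By the local comparability of $d_*$ with Euclidean distance, the supports have bounded overlap. Hence $|\nabla\xi_\alpha|\le C\xi_\alpha^{3/4}/\rho_\alpha$ for $\alpha\ge1$.

For a sheet $S$ of the flat set $D(x_\alpha,\rho_\alpha)$, let $e_S$ be the one of $\pm e$ that is close to $\nu|_S$. Put
$$r_S(x)=\inf_{y\in S}\big(r(y)+1.1|x-y|\big).$$
This function is 1.1-Lipschitz. Since $r|_S$ is 1.01-Lipschitz for Euclidean distance, $r_S=r$ on $S$, and only points with $|x-y|\le24\operatorname{dist}(x,S)$ matter in the infimum.

Call $\alpha$ *uncut* if $\alpha=0$ or $\rho_\alpha\le2r_0$. Define
$$\mathbf J_\alpha=\begin{cases}w\tilde\nabla w&\text{if $\alpha$ is uncut},\\[2pt] \sum_{S}F(r_S)^2\,v_{e_S}\tilde\nabla v_{e_S}&\text{otherwise},\end{cases}\qquad \mathbf J=\sum_\alpha\xi_\alpha\mathbf J_\alpha.$$
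The sum over $S$ runs over the zero, one or two sheets of $\alpha$.

Where $\xi_0>0$ only uncut indices occur, so $\mathbf J=w\tilde\nabla w$ there. If $\rho_\alpha\le3r_0$, the sheets of $\alpha$ lie in $\mathcal N$, so $F(r_S)=1$ on $\operatorname{supp}\xi_\alpha$ for large $\ell$.

**Step 3: matching.** Suppose $\xi_\alpha(x)>0$ with $\alpha\geq1$, and that some sheet $S$ of $\alpha$ satisfies
$$\operatorname{dist}(x,S)<2\cdot10^{-3}\rho_\alpha,\qquad|\nu(x)-e_S|<0.1.\tag{9}$$
Every other index $\alpha'\ge1$ with $\xi_{\alpha'}(x)>0$ then has a sheet that coincides with $S$ on the part relevant to $r_S(x)$. Its direction is within $2\theta$ of $e_S$. At $x$ we have $v=w$ for this sheet and $v=0$ for the opposite sheet. So all the fields $\mathbf J_{\alpha'}$ present at $x$ equal $F(r_S)^2w\tilde\nabla w$.

For $\alpha\ge1$ choose a Lipschitz function $\chi_\alpha(x,\nu)\in[0,1]$ that equals 1 unless (9) holds for some sheet, and equals 0 when (9) holds with both constants halved. We may arrange $|\nabla\chi_\alpha|\le C(\rho_\alpha^{-1}+|\nabla\nu|)$. Since $\sum\nabla\xi_\alpha=0$,
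$$\Big|\sum_\alpha\nabla\xi_\alpha\cdot\mathbf J_\alpha\Big|\le\sum_{\alpha\ge1}\chi_\alpha|\nabla\xi_\alpha||\mathbf J_\alpha|.\tag{10}$$

If $x\in\overline{\mathcal S}\cap\operatorname{supp}\xi_\alpha$, its gradient line reaches a sheet of $\alpha$ within length $L$. So $\chi_\alpha=0$ there. Consequently, on $\mathcal S$,
$$\mathbf J=\eta^2w\tilde\nabla w,\qquad \eta=F(\bar r).$$
Here $\bar r=r_S$ for the sheet through $\pi(x)$, and $\eta=1$ where $\xi_0>0$. We have $|\bar r-r\circ\pi|\le2L$, and $\eta=F(r)$ on both sides of $\Sigma^g$. Near $\mathcal B$ we have $\xi_0=1$.

Thus $\mathbf J$ extends across $\Sigma$ to a compactly supported $W^{1,q}$ field, and $\int\operatorname{div}\mathbf J=0$. On $\mathcal S\cup\mathcal B_L$, (8) for $w$ gives
$$\operatorname{div}\mathbf J\ge\eta^2w^2|\nabla\nu|^2-w^2|\nabla\eta|^2.\tag{11}$$

**Step 4: the region $U$.** Each $\mathbf J_\alpha$ is a sum of terms $\eta^2v\tilde\nabla v$, with $v=\psi w$ and $\eta=F(r_S)$. For uncut indices read $\psi=\eta=1$ and $F'=0$. Fix such a term with $\alpha\geq1$, drop the index, and put
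$$Q=\int_U\xi\eta^2v^2|\nabla\nu|^2,\qquad E=\int_U\xi v^2F'(r_S)^2,$$
$$M=\rho_\alpha^{-2}\int_U\xi^{1/2}\chi^2\eta^2v^2,\qquad \omega_\alpha=\rho_\alpha^{-4}|\operatorname{supp}\xi|.$$
By (8), (10) and Young's inequality, this term contributes at least $Q/3-3E-CM$ to $\int_U\operatorname{div}\mathbf J$.

Apply Lemma 3 with $m=\xi^{1/2}\chi^2\eta^2\psi^2$. It vanishes on $\partial U$ by Step 3, and
$$w|\nabla m|\le C\Big(\rho_\alpha^{-1}m^{1/2}w+\xi^{1/2}\eta v|\nabla\nu|+\xi^{1/2}v|F'|\Big).$$
By Cauchy–Schwarz,
$$M\le C\omega_\alpha^{1/2}(M+Q+E)^{1/2}.$$

Next apply Lemma 3 with $m=\xi\psi^2F'(r_S)^2$. We have $F_0'^2\le2\|F_0''\|_\infty F_0$ and $\rho_\alpha\le\ell^{3/4}$. So for large $\ell$, $F'^2\le\rho_\alpha^{-2}F$ and $|F''|\le\rho_\alpha^{-2}$. Hence
$$w|\nabla m|\le C\rho_\alpha^{-2}\xi^{1/2}v\big(|F'|+\eta|\nabla\nu|\big),$$
and therefore
$$E\le C\omega_\alpha^{1/2}(E+Q)^{1/2}+C\delta\int_{\partial U}\xi\psi^2F'(r_S)^2.$$
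By Young's inequality the two bounds combine to give
$$Q/3-3E-CM\ge-C\omega_\alpha-C\delta\int_{\partial U}\xi\psi^2F'(r_S)^2.$$

On $\partial U$, $\psi=1$ for the adjacent sheet and $\psi=0$ for the other. So the boundary terms sum to at most $C\delta\int_{\partial U\cap\overline{\mathcal S}}F'(\bar r)^2$.

Now add (11), use the coarea formula, and replace $\bar r$ by $r\circ\pi$. The replacement costs $o(1)\big(\mu\{r<2K\ell\}+\ell^{-2}V(2K\ell)\big)$. By Lemma 5 and (7) this is $o(1)(N_k+G^*)$, where $G^*=G_{k+1}(6K\ell)$.

Fix $\delta$ so that $1.21(1+\varepsilon)^3+C\delta/\tau\le\frac32$ for all $\varepsilon<10^{-2}$. We obtain
$$\max\Big\{\beta,\int F(r)^2d\mu\Big\}\le\frac32\int F'(r)^2dA+C\sum_{\alpha\text{ active}}\omega_\alpha+o(1)(N_k+G^*),\tag{12}$$
where $\alpha\geq1$ is *active* if $\xi_\alpha\mathbf J_\alpha\not\equiv0$.

**Step 5: summing the errors.** For active $\alpha$, either $x_\alpha\in\mathcal N$ or some sheet of $\alpha$ contains a point with $r\le K\ell$. By (7), for large $\ell$,
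$$\Sigma^g\cap D(x_\alpha,C\rho_\alpha)\subset A_{k+1}(6K\ell).$$
By bounded overlap, the indices with $\rho_\alpha\in(s/2,s]$ and centre in a given Euclidean ball of radius $Cs$ contribute at most $C/s$ to $\sum\omega_\alpha$.

First take the active indices with $\rho_\alpha<\ell^{3/4}$ and $\rho_\alpha\in(s/2,s]$, for dyadic $s\ge r_0$. Choose a maximal subset of their centres with mutual Euclidean distances at least $3Cs$, where $C$ is as in Lemma 4. By that lemma it has at most $C_\kappa\beta+CG^*\log s$ points. Summing over $s$, these indices contribute at most
$$Cr_0^{-1}\big(C_\kappa\beta+G^*\log r_0\big).$$

If $\alpha$ is active and $\rho_\alpha=\ell^{3/4}$, it has a sheet of area at least $c\ell^{3/2}$ inside $\{r<2K\ell\}$. The same covering argument bounds the contribution of these indices by $C\ell^{-9/4}V(2K\ell)=o(1)(N_k+G^*)$.

The left side of (12) is at least $\frac34\big(\beta/3+\int F^2d\mu\big)$. Choosing $r_0$ large in terms of $\kappa$ and $\varepsilon$ only, the proposition follows. ∎

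## 6. Proof of Theorem A

Let $\lambda$ be large and $r=r_{X_k}$.

**Area growth.** Apply Proposition 8 with $K=2$ and $\ell\ge\lambda$. Choose $F_0(s)\ge(1-s)_+$ with $|F_0'|\le1$ and support in $[0,1+\varepsilon]$. With $I=\int(1-r/\ell)_+^2d\mu$ we get
$$I\le2\ell^{-2}V((1+\varepsilon)\ell)+\varepsilon G_{k+1}(12\ell)+N_k.$$
Lemma 5 gives
$$\ell^{-2}V((1+\varepsilon)\ell)\le CN_k+\tfrac14I+C\varepsilon G_{k+1}(12\ell).$$
Since $2\cdot\frac14<1$, these combine to give
$$V(\ell)\le C\ell^2\big(N_k+\varepsilon G_{k+1}(12\ell)\big).\tag{13}$$

**Logarithmic cutoff.** Let $K\ge100$ and $\ell=\lambda$. Choose $F_0=1$ on $[0,2]$, supported in $[0,K]$, with $|F_0'(s)|\le C/(s\log K)$. We have $r\le\lambda$ on $A_k(\lambda)$. Proposition 8, together with (13) on dyadic shells, gives
$$\frac\beta4+G_k(\lambda)\le\frac{CN_k}{\log K}+C\varepsilon G_{k+1}(CK\lambda)\qquad\text{for }\lambda\ge\lambda_0(K).\tag{14}$$

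**Summing over generations.** Let $q=1/(2C)$, with $C\geq1$ from Lemma 7. For fixed $\lambda$ the $N_k$ are bounded, so that lemma gives
$$\sum_{k\geq0}q^kN_k\le CN_{-1}+C\sum_{k\geq0}q^kG_k(C\lambda).$$
Define the nondecreasing function
$$\Gamma(\lambda)=\limsup_{\Lambda\to\infty}\frac1N\Big(\beta+\sum_{k\geq0}q^kG_k(\lambda)\Big).$$
By (5) and the trivial volume bound, $1/C_1\le\Gamma(\lambda)\le C_1\lambda^3$. Multiplying (14) by $q^k$ and summing, we obtain
$$\Gamma(\lambda)\le\frac{C_0}{\log K}\big(C_1+\Gamma(C_0\lambda)\big)+C_0\varepsilon\,\Gamma(C_0K\lambda)\tag{15}$$
for all $K\geq100$ and $\lambda\geq\lambda_0(K)$. The constant $C_0\geq1$ does not depend on $K$, $\varepsilon$, $\kappa$ or $r_0$.

Choose $K_0$ with $C_0^5/\log K_0\le\frac14$. Then fix $\varepsilon$ with $C_0\varepsilon(C_0K_0)^4\le\frac14$. This determines $\kappa$ and $r_0$.

The quantity $\Psi(\lambda)=\sup_{s\ge\lambda}s^{-4}\Gamma(s)$ is finite. By (15) with $K=K_0$, it satisfies $\Psi(\lambda)\le C_1\lambda^{-4}+\frac12\Psi(\lambda)$ for large $\lambda$. Hence $\Gamma\le2C_1$, and $\Gamma_\infty=\lim_{\lambda\to\infty}\Gamma(\lambda)$ is finite.

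In (15), let $\lambda\to\infty$ and then $K\to\infty$. This gives $\Gamma_\infty\le\frac14\Gamma_\infty$, which contradicts $\Gamma\ge1/C_1$. ∎

## 7. Proof of Theorem B

Notation from Sections 3–6 is now released. The solution $u$ is stable, and so are its limits $u^\pm$ as $x_4\to\pm\infty$. Admissibility passes to subintervals. So $u^\pm$ are 1D, by Theorem A or by hypothesis. It remains to replace Savin's theorem. We use harmonic approximation, in the spirit of [W].

**Minimality.** We have $u^\pm\in\mathcal L$, hence $a,b\in\mathcal L$. By Lemma 2 we may normalize $W(a)=W(b)=0$, with $W>0$ in between and $P=W(u)-|\nabla u|^2/2\ge0$. Put
$$e=\tfrac12|\nabla u|^2+W(u),\qquad\Phi(t)=\int_a^t\sqrt{2W},\qquad\sigma=\Phi(b).$$
The functions $u^\pm$ are calibrated by $\Phi$, so they minimize the energy among $[a,b]$-valued compact perturbations. By [AAC, Theorem 4.4], $u$ minimizes among competitors lying between $u^-$ and $u^+$. Truncating by $u^\pm$, as in [JM], shows that $u$ minimizes among all $[a,b]$-valued competitors. In particular $\int_{B_R}e\le CR^3$.

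Fix $\delta$ small, so that $W$ is monotone within $\delta$ of $a$ and of $b$. Let $\mathcal K=\{a+\delta\le u\le b-\delta\}$, and assume $0\in\mathcal K$. Then
$$B_{2s}(x)\cap\mathcal K=\emptyset\ \Longrightarrow\ \int_{B_s(x)}e\le Cs^2.\tag{16}$$
Indeed, Lemma 3 bounds the gradient term. If, say, $u>b-\delta$ in the ball, comparison with $u+(b-u)\zeta$ for a cutoff $\zeta$ bounds the potential term.

**A mean value inequality.** The tensor $T=eI-\nabla u\otimes\nabla u$ is divergence free. Since $P\geq0$, it satisfies $0\le T\le eI$ and $\operatorname{tr}T\ge3e$.

Let $\varphi\ge0$ be convex and $C^{1,1}$, and let $G\geq0$ be smooth with compact support. Testing $\operatorname{div}T=0$ with $\varphi\nabla G-G\nabla\varphi$ gives $\int\varphi\,T:D^2G\ge0$. The function $G_0=(1+|x-x_0|^2)^{-1/2}$ satisfies $T:D^2G_0\le-3G_0^5e$. Cutting it off at scale $s\geq2$ gives, for $x_0\in\mathcal K$,
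$$\min_{B_1(x_0)}\varphi\le Cs^{-3}\int_{B_s(x_0)}\varphi\,e.\tag{17}$$

**Blow-down.** The Modica–Mortola theorem [M2] holds for any continuous double-well potential. It shows that blow-downs of $u$ subconverge to a perimeter-minimizing set, with the energy measures converging to $\sigma$ times its perimeter.

By (17) with $\varphi=1$, limits of rescaled points of $\mathcal K$ lie on the boundary of this set. In $\mathbb R^4$ a nonempty minimizing boundary is a hyperplane. Hence
$$H(R):=R^{-1}\min_{|p|=1}\ \max_{\mathcal K\cap\overline B_R}|p\cdot x|\to0\qquad(R\to\infty).$$

Rescale $B_R$ to $B_1$ and put $\varepsilon=1/R$, $H=H(R)$ and $d\mu=(\varepsilon|\nabla u|^2/2+W(u)/\varepsilon)dx$. Use coordinates $(y,z)$ in which the optimal plane is $\{z=0\}$. By (16), for $s\ge2H$,
$$\mu\big(B_{9/10}\cap\{s\le|z|\le2s\}\big)\le C\varepsilon/s,\qquad\text{so}\qquad\int_{B_{9/10}\cap\{|z|\ge2H\}}z^2d\mu\le C\varepsilon.\tag{18}$$
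Test the rescaled identity $\operatorname{div}T=0$ with $z\zeta^2e_z$ and use $T\ge0$. This gives
$$\int_{B_{4/5}}\varepsilon|\nabla_yu|^2\le\int_{B_{4/5}}T_{zz}\le C\int_{B_{9/10}}z^2d\mu\le C(H^2+\varepsilon).\tag{19}$$

**Claim.** *There is $\vartheta\in(0,1)$ such that $H(\vartheta R)\le\frac12H(R)+CR^{-1/2}$ for large $R$.*

Since $H(\vartheta R)\le H(R)/\vartheta$, it suffices to consider a sequence $R\to\infty$ along which $\varepsilon=o(H^2)$. Let $D=\{|y|<1/2\}$, and orient $z$ so that $u\to b$ for $z>0$.

On $D\times(-3,3)$ put $\Phi_R(y,t)=\Phi(u(y,Ht))$. The measure $|\partial_t\Phi_R|$ is bounded by the push-forward of $\mu$. By (19), $\nabla_y\Phi_R$ is bounded in $L^1$. Also $\iint W(u)\,dy\,dt\le C\varepsilon/H\to0$.

So $\Phi_R$ subconverges in $L^1$ to a function with values in $\{0,\sigma\}$, equal to $0$ for $t<-1$ and to $\sigma$ for $t>1$. The limit $\bar\mu$ of the push-forwards dominates its $t$-variation and has mass at most $\sigma|D|$. So almost every vertical line has exactly one jump. The limit function is therefore $\sigma1_{\{t>g(y)\}}$ with $|g|\le1$, and $\bar\mu$ is carried by the graph of $g$.

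We show that $g$ is harmonic. Let $\zeta\in C_c^\infty(D)$, and let $\chi(z)$ be a cutoff in $(-\frac12,\frac12)$ equal to 1 near 0. Testing $\operatorname{div}T=0$ with $\zeta\chi e_z$ and using (19) gives
$$\int\varepsilon u_z\nabla_yu\cdot\nabla\zeta\,\chi=O(H^2).$$
Moreover, over $D\times\mathbb R$,
$$\int\chi\big(\sqrt\varepsilon u_z-\sqrt{2W/\varepsilon}\big)^2\le2\int\chi\,d\mu-2\int\chi\,\partial_z\Phi(u)\to0.$$
With (19), these two facts give $\int\Phi(u)\chi\Delta\zeta=o(H)$.

Off $\mathcal K$, the distance from $\Phi(u)$ to $\{0,\sigma\}$ is at most $C\sqrt{W(u)}$, by monotonicity of $W$. So by (18), replacing $\Phi(u)$ by $\sigma1_{\{z>0\}}$ on $\{|z|>2H\}$ costs $O(\varepsilon|\log\varepsilon|)=o(H)$. Dividing by $H$ gives $\int g\Delta\zeta=0$.

Now let $(y_R,z_R)$ be rescaled points of $\mathcal K\cap B_{1/4}$ with $y_R\to y_0$. Apply (17) on a small fixed rescaled radius $s$, with
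$$\varphi=\Big(z-H\max_{|y-y_0|\le2s}g\Big)_+^2.$$
By (18) and the description of $\bar\mu$, the right side is $o(H^2)$. The same argument works from below. Letting $s\to0$ gives $z_R/H\to g(y_0)$, and in particular $g(0)=0$. Taylor's formula for $g$ now gives $H(\vartheta R)\le(C\vartheta+o(1))H$, which proves the claim.

**Conclusion.** Iterating the claim down from infinity gives $H(R)\le CR^{-1/2}$. Let $p_R$ be the optimal direction. In the original scale, (19) reads
$$\int_{B_{4R/5}}\big(|\nabla_{p_R^\perp}u|^2+P\big)\le CR^2.$$
Since $e=|\nabla u|^2+P$, (17) shows that $\int_{B_R}|\nabla u|^2$ is comparable to $R^3$. So, up to sign, $|p_R-p_{2R}|\le CR^{-1/2}$. The dyadic limit $p$ therefore satisfies $\int_{B_R}|\nabla_{p^\perp}u|^2\le CR^2$.

The Liouville theorem of [BCN, AC] states that if $\operatorname{div}(\phi^2\nabla v)=0$ with $\phi>0$ and $\int_{B_R}\phi^2v^2\le CR^2$, then $v$ is constant. Hence $\partial_\xi u/\partial_4u$ is constant for every $\xi\perp p$. So $u$ is invariant in two independent directions. It is then a bounded stable solution in $\mathbb R^2$, and therefore 1D. ∎

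## 8. Proof of Theorem C

**(i)** Write points as $(x,y)\in\mathbb R^3\times\omega$. Let $h>0$ solve the linearized Neumann problem, and put $\sigma=\nabla_yu/h$. Then $\operatorname{div}(h^2\nabla\sigma)=0$. Convexity gives $\partial_{\mathbf n}|\nabla_yu|^2\le0$ on the boundary [N, Lemma 1], where $\mathbf n$ is the outward normal. So for cutoffs $\zeta(x)$,
$$\int h^2|\nabla\sigma|^2\zeta^2\le4\int|\nabla_yu|^2|\nabla\zeta|^2.$$

The field $\sigma$ is tangent to $\partial\omega$, so $\int_\omega|\sigma|^2\le C\int_\omega|\nabla_y\sigma|^2$. By Harnack's inequality, $h$ is comparable to a constant on each section. Therefore
$$\int_{B_R\times\omega}|\nabla_yu|^2\le CR^{-2}\int_{B_{2R}\times\omega}|\nabla_yu|^2.$$
Since $\nabla u$ is bounded, iteration gives $\nabla_yu=0$. Theorem A now applies.

**(ii)** Let $\Omega=\{x_n>\log(2\cosh|x'|)\}$. All its principal curvatures are positive, and $0\notin\overline\Omega$. On $\partial\Omega$ we have $\mathbf n\cdot e_n\le-1/\sqrt2$, and $x\cdot\mathbf n$ is negative and exponentially small at infinity.

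Take $f(u)=u^p$ with $p$ a large integer. Put $s=2/(p-1)$, $A^{p-1}=s(n-2-s)$ and $k=(n-2)/2$. Then $\bar u=A|x|^{-s}$ is a bounded solution of (1) in $\Omega$. Its normal derivative is positive and exponentially small, so it is a supersolution of the Neumann problem.

As $p\to\infty$, $pA^{p-1}\to2(n-2)$, and this is less than $k^2$ because $n\ge11$. So for large $p$ and small $\epsilon>0$, the function $\phi=|x|^{-k}(1-\epsilon x_n/|x|)$ satisfies
$$-\Delta\phi\ge p\bar u^{p-1}\phi\ \text{ in }\Omega,\qquad\partial_{\mathbf n}\phi\ge c|x|^{-k-1}\ \text{ on }\partial\Omega.$$

By convexity of $t^p$ on $t\geq0$, the function $(\bar u-M\phi)_+$ is a subsolution for large $M$. It is nonzero because $k>s$. Monotone iteration gives a solution $u$ with $(\bar u-M\phi)_+\le u\le\bar u$. This solution is nonzero and tends to 0 at infinity, so it is not constant. It is stable, because $\phi$ is a positive supersolution of its linearized Neumann problem. ∎
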